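\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cF}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\power}{\mathcal P}
\newcommand{\forces}{\Vdash}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Col}{Col}

\title[The Local Continuum Hypothesis With $\DC_\kappa$]{Separating the Local Continuum Hypothesis From Well-Orderability With $\DC_\kappa$}
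\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Specker proved in $\ZF$ that an infinite set $X$ can be well-ordered if no cardinal lies strictly between $|X|$ and $|\power(X)|$, and none lies strictly between $|\power(X)|$ and $|\power(\power(X))|$. He asked in 1954 whether the first assumption is enough. We show that it is not. Relative to the consistency of $\ZF$ alone, there can be a counterexample which is a set of real numbers. We also show that for every $\kappa$ there can be a counterexample in a model of $\ZF+\DC_\kappa$, with a prescribed partial order embedded into the cardinals below it.
\end{abstract}
\maketitle

\section{Introduction}

The generalized continuum hypothesis can be stated without any mention of well-orderings. For an infinite set $X$, let $\CH(X)$ say that there is no cardinal strictly between $|X|$ and $|\power(X)|$. Lindenbaum and Tarski announced in \cite{LT}, and Sierpi\'nski proved in \cite{Sierpinski}, that if $\CH(X)$ holds for every infinite $X$ then the axiom of choice holds. The argument is local, as only three instances of the hypothesis are needed to well-order a given set. Specker reduced the number to two, by showing that $\CH(X)$ and $\CH(\power(X))$ together imply that $\power(X)$ can be well-ordered (see \cite{Specker}). He asked whether $\CH(X)$ by itself implies that $X$ can be well-ordered.

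This question is the subject of Kanamori and Pincus' paper \cite{KP}, where it is left open, and we know of no solution since. It is known that $\CH(X)$ does not yield a well-ordering of $\power(X)$. In the models of Solovay \cite{Solovay} and Truss \cite{Truss} every uncountable set of reals has a perfect subset, so $\CH(\omega)$ holds, and the reals cannot be well-ordered. Schlicht proved an analogue of Solovay's perfect set theorem for uncountable regular cardinals, from an inaccessible cardinal (see \cite{Schlicht}). In all these examples $X$ itself is an ordinal.

In this paper we answer Specker's question negatively, without large cardinals. We begin from the method which Karagila used in \cite{Karagila} to embed partial orders into the cardinals. One adds Cohen subsets of a regular cardinal, and keeps the sets which depend on only a few of them. Exchanging two of the generic subsets shows that certain maps do not exist, while the closure of the forcing and of the family of supports preserves dependent choice. We use this method to produce the set $X$, and this is why our counterexamples are compatible with any fixed amount of dependent choice.

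Two more things are needed in order to empty the interval above $|X|$. First, we show that the subsets of $X$ have canonical codes in $2^\kappa$, where $\kappa$ is the cardinal to which the Cohen subsets were added. Second, we collapse cardinals as Truss does, and prove a form of the perfect set theorem in which ``countable'' is replaced by ``of cardinality at most $|X|$''. In the simplest case $X$ is equipotent with the set of finite sequences from an infinite Dedekind-finite set of Cohen reals.

The model is defined in Section~3, the codes are given in Section~4, and the proof is completed in Section~5. In Section~6 we draw the consistency results, and observe that $\DC_\kappa$ cannot be replaced by choice for all well-ordered families.

\section{Basic Definitions}

We write $|X|\leq|Y|$ if $X$ can be injected into $Y$, and $|X|\leq^\ast|Y|$ if $X$ is empty or is a surjective image of $Y$. The \textbf{local continuum hypothesis} $\CH(X)$ states that whenever $|X|\leq|Y|\leq|\power(X)|$, either $|Y|=|X|$ or $|Y|=|\power(X)|$. The \textbf{Hartogs number} $\aleph(X)$ is the least ordinal which cannot be injected into $X$. We use $2^\kappa$ both for the set of functions from $\kappa$ to $2$ and, in models of $\ZFC$, for its cardinality.

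The principle $\DC_\delta$ states that if a relation assigns to each sequence of length $<\delta$ from a non-empty set at least one possible next term in that set, then there is a sequence of length $\delta$ which obeys the relation at every step. We write $\DC_{<\lambda}$ when this holds for all cardinals $\delta<\lambda$.

Let $\kappa$ be an infinite regular cardinal. A notion of forcing is \textbf{$\kappa$-closed} if every descending sequence of length $<\kappa$ has a lower bound, so every forcing is $\omega$-closed. We denote by $\Add(\kappa,I)$ the partial functions from $I\times\kappa$ to $2$ of size $<\kappa$, and by $\Col(\kappa,\mu)$ the sequences of length $<\kappa$ from $\mu$. Both are ordered by reverse inclusion, and we identify their generic filters with the functions they determine.

Two forcings are \textbf{equivalent} if their Boolean completions are isomorphic. A fixed isomorphism translates generic filters for one into generic filters for the other, also over larger models, and corresponding filters generate the same extension.

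Besides the product lemma, we use the following standard facts about forcing over a transitive model $W$ of $\ZFC$ (see \cite[Chapters~15 and~16]{Jech} and \cite{Cummings}).
\begin{enumerate}
\item[(F1)] If $K$ and $K'$ are mutually generic over $W$, then every member of $2^\kappa$ which lies in both $W[K]$ and $W[K']$ lies in $W$.
\item[(F2)] If $K$ is $\PP$-generic over $W$ and $g\in W[K]$ is generic over $W$ for some forcing, then $W[K]$ is a generic extension of $W[g]$ by a quotient of the Boolean completion of $\PP$.
\item[(F3)] Suppose that $\pi\colon\DD\to\QQ$ is a \textbf{projection}: it preserves the order and the maximum, and whenever $q\leq\pi(d)$ there is $d'\leq d$ with $\pi(d')\leq q$. If $K$ is $\DD$-generic over $W$, then its image generates a $\QQ$-generic filter $g$, and $K$ is generic over $W[g]$ for $\{d\in\DD\mid\pi(d)\in g\}$.
\end{enumerate}

The next lemma is also well known (see \cite[Section~14]{Cummings}). We include the proof because we need it for orders which may not be separative.

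\begin{lemma}[$\ZFC$]\label{absorb}
Let $\kappa<\mu$ be regular cardinals. If $\PP$ is $\kappa$-closed, $|\PP|\leq\mu$, and $\PP$ forces $|\mu|=\kappa$, then $\PP$ is equivalent to $\Col(\kappa,\mu)$.
\end{lemma}
\begin{proof}
Since $\mu$ is regular and is collapsed, there is an antichain of size $\mu$ below every condition. Let $\dot f$ name a map from $\kappa$ onto the generic filter. By recursion on $\xi<\kappa$ we choose a maximal antichain $\{p_\sigma\mid\sigma\in\mu^{\xi+1}\}$, so that longer sequences get stronger conditions.

Given $\tau\in\mu^\xi$, let $O_\tau$ be the set of conditions which are below $p_{\tau\res(\eta+1)}$ for all $\eta<\xi$. By closure it is not empty. Let $\{p_{\tau\cat\zeta}\mid\zeta<\mu\}$ be an antichain of size $\mu$, maximal in $O_\tau$, whose members decide $\dot f(\xi)$. By closure again, any condition can be extended to lie below a member of each of the earlier antichains, and it then belongs to some $O_\tau$. So the new antichain is maximal in $\PP$.

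The map $\sigma\mapsto p_\sigma$ is defined on a dense subset of $\Col(\kappa,\mu)$, and it preserves order and incompatibility. Given $p\in\PP$, some extension of $p$ forces $\dot f(\xi)=p$ for some $\xi$. This extension is compatible with some $p_\sigma$ where $\sigma\in\mu^{\xi+1}$, and then $p_\sigma$ forces that $p$ is in the generic filter. So the range of the map is dense in the completion of $\PP$.
\end{proof}

\section{Constructing the Model}

Let $\fM$ be a countable transitive model of $\ZFC+V=L$. In $\fM$, let $\lambda\leq\kappa$ be infinite regular cardinals such that
\[|\power(\delta)|<\kappa\quad\text{for all }\delta<\lambda.\]
We may take $\lambda=\kappa=\omega$, or any regular $\lambda$ with $\kappa=\lambda^+$. This section and the next two prove the following theorem.

\begin{theorem}\label{main}
There is a transitive model $\fN$ of $\ZF+\DC_{<\lambda}$, lying between $\fM$ and a $\kappa$-closed generic extension of $\fM$, and there is $X\in\fN$ such that the following hold in $\fN$:
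\begin{enumerate}
\item $X$ cannot be well-ordered, and in fact $(\power(\kappa),\subseteq)$ embeds into the cardinals below $|X|$;
\item $|\power(X)|=|2^\kappa|$;
\item for every $Y\subseteq 2^\kappa$, either $|Y|\leq|X|$ or $|Y|=|2^\kappa|$.
\end{enumerate}
In particular $\fN\models\CH(X)$.
\end{theorem}

We define the forcing in $\fM$. For $\alpha<\kappa$ let $\mu_\alpha=\kappa^{+(\alpha+1)}$. For an interval $J\subseteq\kappa$ let $\CC_J$ be the product of $\Col(\kappa,\mu_\alpha)$ for $\alpha\in J$, with supports of size $<\kappa$. If $J$ has a largest element $\beta$, then $|\CC_J|=\mu_\beta$ by $\GCH$. In that case Lemma~\ref{absorb} shows that $\CC_J$ is equivalent to $\Col(\kappa,\mu_\beta)$, and so is its restriction below any condition. Let
\[\PP=\CC_{[0,\kappa)}\times\Add(\kappa,\kappa),\]
and let $G\times H$ be $\PP$-generic over $\fM$. We write $G_J$ for the part of $G$ in $\CC_J$, and $H_E$ for the part of $H$ in $\Add(\kappa,E)$.

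The forcing $\PP$ is $\kappa$-closed, so it adds no sequences of length $<\kappa$ from $\fM$. We will use this constantly. It implies that $\kappa$ and $\lambda$ remain regular, and that the forcings above have the same definitions, and are still $\kappa$-closed, in every intermediate model. It also implies that for $\delta<\lambda$ all the subsets of $\delta$ and all the filters on $\delta$ are in $\fM$. Unless we say otherwise, we argue in $\fM[G\times H]$.

We say that a set is \textbf{small} if it has size $<\lambda$. We define the following objects.
\begin{itemize}
\item For $i<\kappa$, $a_i\in 2^\kappa$ is the $i$th function added by $H$. For $E\subseteq\kappa$ let $A_E=\{a_i\mid i\in E\}$, and let $A=A_\kappa$.
\item For $\alpha<\kappa$ and a small $E\subseteq\kappa$, $W_{\alpha,E}=\fM[G_{[0,\alpha]}\times H_E]$.
\item $R_\alpha$ is the union of the sets $2^\kappa\cap W_{\alpha,E}$ over all small $E$, and $R=\bigcup_{\alpha<\kappa}R_\alpha$.
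\end{itemize}
By genericity the $a_i$ are distinct, and each member of $2^{<\kappa}$ is extended by $\kappa$ of them.

A \textbf{tuple} is a function $t\colon\delta\to A$ with $\delta<\lambda$. For $\xi<\kappa$ we write $t[\xi]$ for $\langle t(j)\res\xi\mid j<\delta\rangle$, which we also regard as a condition in $\Add(\kappa,\delta)$. The sequence of indices of the entries of $t$ is in $\fM$, so an injective tuple is $\Add(\kappa,\delta)$-generic over $\fM[G]$. We say that $\xi$ \textbf{separates} a subset of $A$ if its members have distinct restrictions to $\xi$. A small set is separated by all large enough $\xi<\kappa$.

We say that $(\alpha,E)$ is a \textbf{support} of $x$ if $x$ is definable in $\fM[G\times H]$ from $A$, $R$ and a parameter in $W_{\alpha,E}$. Increasing $\alpha$, or enlarging $E$ to another small set, gives another support. Let $\fN$ be the class of those $x$ such that every member of the transitive closure of $\{x\}$ has a support.

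The generic filter which generates $W_{\alpha,E}$ is coded by a subset of $\mu_\alpha$, and $|\mu_\alpha|=\kappa$ in that model. So $W_{\alpha,E}$ has the form $L[r]$ for some $r\in R$. It follows that $\fN$ consists of the sets which are hereditarily definable from ordinals, $A$, $R$ and finitely many members of $R$. Therefore $\fN$ is a transitive model of $\ZF$, and is definable from $A$ and $R$ (see \cite[Chapter~13]{Jech}). It contains $A$ and $R$, and includes every $W_{\alpha,E}$.

Note that the set $\bigcup_\alpha(2^\kappa\cap W_{\alpha,\varnothing})$ is not among the parameters. The argument of Section~5 depends on $\fN$ not remembering which members of $R$ came from the collapse alone.

The first proposition is the argument of \cite[Lemma~1]{Karagila} in the present setting.

\begin{prop}\label{dc}
Every sequence of length $<\lambda$ from $\fN$ which lies in $\fM[G\times H]$ belongs to $\fN$. Therefore $\fN\models\DC_{<\lambda}$.
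\end{prop}
\begin{proof}
Let $f\colon\delta\to\fN$ with $\delta<\lambda$. For each $j<\delta$ choose $r_j\in R$ and an ordinal $\zeta_j$ such that $f(j)$ is the $\zeta_j$th set in the canonical well-ordering of the sets which are ordinal definable from $A$, $R$ and $r_j$. By the regularity of $\kappa$ and $\lambda$, all the $r_j$ lie in one $W_{\alpha,E}$. The rest of the forcing is $\kappa$-closed over this model, so the sequence $\langle(r_j,\zeta_j)\mid j<\delta\rangle$ lies there too. Hence $(\alpha,E)$ is a support of $f$, and $f\in\fN$.

It follows that a relation which satisfies the hypothesis of $\DC_\delta$ in $\fN$ satisfies it in $\fM[G\times H]$. The axiom of choice gives the required sequence there, and this sequence is in $\fN$.
\end{proof}

Let $\dot A$ and $\dot R$ be names which express the definitions of $A$ and $R$ from the generic filter. We say that a filter $G'\times H'$, $\PP$-generic over $\fM$, is a \textbf{rearrangement} if it generates the same extension as $G\times H$ and interprets $\dot A$ and $\dot R$ as $A$ and $R$. If a condition in a rearrangement forces $\varphi(\dot x,\dot A,\dot R)$, then $\varphi(\dot x^{G'\times H'},A,R)$ is true in $\fM[G\times H]$.

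There are two simple ways to obtain rearrangements. We may replace each $a_i$ by $a_{\pi(i)}$, where $\pi\in\fM$ is a permutation of $\kappa$; this only permutes the models $W_{\alpha,E}$. We may also overwrite initial segments of the collapsing functions by a given condition of $\CC_{[0,\kappa)}$; this leaves every $W_{\alpha,E}$ as it was.

The second part of the next lemma is a version of the continuity lemma of Halpern and L\'evy \cite{HL}.

\begin{lemma}\label{cont}
Let $\alpha<\kappa$ and let $E\subseteq\kappa$ be small.
\begin{enumerate}
\item If $x\in 2^\kappa$ has support $(\alpha,E)$, then $x\in W_{\alpha,E}$. Hence $2^\kappa\cap\fN=R$.
\item Suppose that $w\in W_{\alpha,E}$, that $t$ is an injective tuple from $A\setminus A_E$, and that $\varphi(t,w,A,R)$ holds. Then there is $\xi<\kappa$ such that $\varphi(t',w,A,R)$ holds for every injective tuple $t'$ from $A\setminus A_E$ with $t'[\xi]=t[\xi]$.
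\end{enumerate}
\end{lemma}
\begin{proof}
Let $\PP_0=\CC_{[0,\alpha]}\times\Add(\kappa,E)$, and call $(q,p)\in\PP$ admissible if its restriction to $\PP_0$ is in $G_{[0,\alpha]}\times H_E$. We claim that an admissible condition belongs to a rearrangement which agrees with $G\times H$ on $\PP_0$. First overwrite the collapsing functions above $\alpha$ by $q$. Then, for the indices $i\notin E$ mentioned in $p$, choose distinct $\pi(i)\notin E$ such that $a_{\pi(i)}$ extends $p(i,\cdot)$. This partial injection has size $<\kappa$, so it is in $\fM$, where it extends to a permutation of $\kappa$ fixing $E$ pointwise. Replacing each $a_i$ by $a_{\pi(i)}$ proves the claim.

For (1), suppose that $x(\eta)=1$ if and only if $\psi(\eta,w,A,R)$, where $w$ has a $\PP_0$-name $\dot w$. By the claim and the forcing theorem, $x(\eta)=1$ if and only if some admissible condition forces $\psi(\check\eta,\dot w,\dot A,\dot R)$. This defines $x$ in $W_{\alpha,E}$.

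For (2), write $t(j)=a_{e(j)}$, let $\dot t$ be the canonical name given by $e$, and let $\dot w$ be a $\PP_0$-name for $w$. Take $(q,p)\in G\times H$ which forces $\varphi(\dot t,\dot w,\dot A,\dot R)$, and take $\xi$ with $\dom p\subseteq\kappa\times\xi$. Let $t'$ be as in the statement, with $t'(j)=a_{e'(j)}$. Then $a_{e'(j)}$ extends $p(e(j),\cdot)$, so in the construction of $\pi$ we may begin by setting $\pi(e(j))=e'(j)$ for all $j$. The resulting rearrangement contains $(q,p)$, interprets $\dot w$ as $w$, and interprets $\dot t$ as $t'$.
\end{proof}

We can now define $X$. Let $\delta<\lambda$ and let $\cF$ be a filter on $\delta$, where we allow the improper filter $\power(\delta)$. For $t\in A^\delta$ let
\[t/\cF=\bigl\{t'\in A^\delta\bigm|\{j<\delta\mid t(j)=t'(j)\}\in\cF\bigr\}.\]
Let $B$ be the set of all the classes $t/\cF$, for all such $\delta$, $\cF$ and $t$, and let
\[X=B\times\kappa.\]
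All the tuples and all the filters are in $\fN$, so $X\in\fN$. In $\fN$ we have $\kappa\leq|X|$, and by taking the proper filter on $\delta=1$ we have $|A|\leq|X|$.

For $I\subseteq\kappa$ let $D_I$ be the set of those $a\in A$ such that the least $\eta$ with $a(\eta)=1$ is in $I$. These sets play the role of the sets $D_Q$ in \cite[Section~3]{Karagila}.

\begin{prop}\label{order}
The following hold in $\fN$. For $I,J\subseteq\kappa$,
\[I\subseteq J\iff|D_I|\leq|D_J|\iff|D_I|\leq^\ast|D_J|.\]
Moreover $\lambda\nleq|A|$. In particular neither $A$ nor $X$ can be well-ordered.
\end{prop}
\begin{proof}
No $a\in A\setminus A_E$ has a support of the form $(\alpha,E)$, since by Lemma~\ref{cont}(2) its definition would be satisfied by other members of $A$.

The implications from left to right are clear. Suppose that $\eta\in I\setminus J$ and that $f\colon D_J\to D_I$ is a surjection with support $(\alpha,E)$. Choose $i\notin E$ with $a_i\in D_{\{\eta\}}$, and choose $j$ with $f(a_j)=a_i$. Then $j\neq i$ and $(\alpha,E\cup\{j\})$ is a support of $a_i$, which is impossible. So $A$ has subsets of incomparable cardinalities, and it cannot be well-ordered.

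Similarly, a function from $\lambda$ to $A$ with support $(\alpha,E)$ takes all its values in the small set $A_E$, so it is not injective.
\end{proof}

\section{Coding the Power Set}

By Lemma~\ref{cont}, membership in a set of tuples from $\fN$ is not affected by slight changes to the entries, as long as the entries in a certain small set are left alone. We do not try to choose this small set. Instead, the code of a set of tuples will record approximations to all the possible choices.

Let $\delta<\lambda$ and $S\subseteq A^\delta$. We say that an injective tuple $s$ is a \textbf{base} for $S$ if for every $t\in A^\delta$ there is $\xi<\kappa$ such that
\[t\in S\iff\sigma\circ t\in S\]
for every $\sigma\colon\rng t\to A$ which fixes $\rng t\cap\rng s$ pointwise and satisfies $\sigma(a)\res\xi=a\res\xi$ for all $a\in\rng t$.

\begin{lemma}\label{base}
If $S\subseteq A^\delta$ has support $(\alpha,E)$, then every injective tuple $s$ which enumerates $A_E$ is a base for $S$.
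\end{lemma}
\begin{proof}
Given $t\in A^\delta$, let $v$ be an injective tuple enumerating $\rng t\setminus A_E$, and write $t=(s\cat v)\circ f$. Both $s$ and $f$ are in $W_{\alpha,E}$. Apply Lemma~\ref{cont}(2) to $v$ and to whichever of the statements $(s\cat v)\circ f\in S$ and $(s\cat v)\circ f\notin S$ is true. Increase the resulting $\xi$ so that it separates $A_E\cup\rng t$. If $\sigma$ is as in the definition, then $\sigma\circ v$ is an injective tuple from $A\setminus A_E$, and $(\sigma\circ v)[\xi]=v[\xi]$. Since $\sigma\circ t=(s\cat(\sigma\circ v))\circ f$, we are done.
\end{proof}

For a tuple $s$ of length $\rho$ let $\tau_S(s)=\{f\colon\delta\to\rho\mid s\circ f\in S\}$. We define the \textbf{code} of $S$ to be
\[c_\delta(S)=\bigl\{(s[\xi],\tau_S(s))\bigm| s\text{ is a base for }S,\ \xi<\kappa\bigr\}.\]
There are at most $|\power(\delta\times\rho)|<\kappa$ functions from $\delta$ to $\rho$, so $\tau_S(s)\in\fM$. Therefore $c_\delta(S)$ is a subset of $\Sigma=H(\kappa)^\fM$, the collection of sets of hereditary size $<\kappa$ in $\fM$. This collection has size $\kappa$ in $\fM$. The map $(\delta,S)\mapsto c_\delta(S)$ for $S\in\fN$ belongs to $\fN$, since by Proposition~\ref{dc} its definition has the same meaning there.

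\begin{lemma}\label{code}
If $S,S'\subseteq A^\delta$ are in $\fN$ and $c_\delta(S)=c_\delta(S')$, then $S=S'$.
\end{lemma}
\begin{proof}
Let $t\in A^\delta$. By Lemma~\ref{base} there is a base $s$ for $S$ with $\rng t\subseteq\rng s$. Let $\rho$ be the length of $s$, and write $t=s\circ f$. As the codes are equal, for every $\xi<\kappa$ we can choose a base $s_\xi$ for $S'$ such that
\[s_\xi[\xi]=s[\xi]\quad\text{and}\quad\tau_{S'}(s_\xi)=\tau_S(s).\]
There are fewer than $\kappa$ subsets of $\rho$. So there are $Z\subseteq\rho$ and an unbounded $\Xi\subseteq\kappa$ such that $\{j<\rho\mid s_\xi(j)=s(j)\}=Z$ for all $\xi\in\Xi$.

Fix $\eta\in\Xi$ which separates $\rng s$. If $s(j)=s_\eta(k)$, then $s(j)\res\eta=s(k)\res\eta$, so $j=k$ and $j\in Z$. Thus $\rng s\cap\rng s_\eta=\{s(j)\mid j\in Z\}$.

Since $s_\eta$ is a base for $S'$, the definition of a base provides an ordinal for $t$. Take $\xi\in\Xi$ above it, and define $\sigma$ on $\rng t$ by $\sigma(s(j))=s_\xi(j)$. This map preserves restrictions to $\xi$, and it fixes $\rng t\cap\rng s_\eta$ pointwise because $s_\xi$ agrees with $s$ on $Z$. As $\sigma\circ t=s_\xi\circ f$, we have
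\[t\in S'\iff s_\xi\circ f\in S'\iff f\in\tau_{S'}(s_\xi)\iff f\in\tau_S(s)\iff t\in S.\qedhere\]
\end{proof}

\begin{prop}\label{power}
In $\fN$, $|\power(X)|=|2^\kappa|$.
\end{prop}
\begin{proof}
Since $\kappa\leq|X|$ we have $|2^\kappa|\leq|\power(X)|$. In $\fM$ there are at most $2^{<\kappa}=\kappa$ filters on each $\delta<\lambda$. So we can list in $\fM$, as $\langle(\delta_\zeta,\cF_\zeta,\eta_\zeta)\mid\zeta<\kappa\rangle$, all the triples which consist of an ordinal below $\lambda$, a filter on it, and an ordinal below $\kappa$. A set $Y\subseteq X$ in $\fN$ is determined by the sets
\[S_\zeta=\{t\in A^{\delta_\zeta}\mid(t/\cF_\zeta,\eta_\zeta)\in Y\},\qquad\zeta<\kappa.\]
By Lemma~\ref{code}, the map $Y\mapsto\bigcup_{\zeta<\kappa}\{\zeta\}\times c_{\delta_\zeta}(S_\zeta)$ is an injection in $\fN$ from $\power(X)$ into $\power(\kappa\times\Sigma)$, and $|\kappa\times\Sigma|=\kappa$.
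\end{proof}

\section{Excluding the Intermediate Cardinals}

Let $Y\subseteq R$ have support $(\alpha,E)$. We will show that $Y$ injects into $X$ if $Y\subseteq R_\alpha$, and that $R$ injects into $Y$ otherwise. The first case is the reason for using filters in the definition of $X$. When $\lambda=\omega$ all these filters are principal, and the argument reduces to the familiar use of least supports in Cohen's model (see \cite{HL}).

\begin{prop}\label{small}
For every $\alpha<\kappa$ there is an injection from $R_\alpha$ into $X$ in $\fN$.
\end{prop}
\begin{proof}
Let $W=W_{\alpha,\varnothing}$. Working in $W$, we say that $(\delta,\cF,u,\dot x)$ is a \textbf{chart} if the following hold:
\begin{enumerate}
\item $\delta<\lambda$ and $\cF$ is a filter on $\delta$;
\item for some $\xi<\kappa$, $u$ is a sequence of length $\delta$ of distinct members of $2^\xi$, regarded as a condition in $\Add(\kappa,\delta)$;
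\item $\dot x$ is a nice $\Add(\kappa,\delta)$-name for a subset of $\kappa$, which we identify with its characteristic function;
\item if $Z\in\cF$, then $u\forces\dot x=\dot z$ for some $\Add(\kappa,Z)$-name $\dot z$;
\item if $Z\in\power(\delta)\setminus\cF$, then $u\forces\dot x\neq\dot z$ for every $\Add(\kappa,Z)$-name $\dot z$.
\end{enumerate}
A tuple $t\in A^\delta$ which extends $u$ is injective, hence generic over $W$. For such $t$ we say that the chart \textbf{represents} $\dot x^t$. Everything which is represented by a chart is in $R_\alpha$.

Conversely, let $x\in R_\alpha$. Then $x=\dot x^t$ for some injective tuple $t$, of length $\delta$ say, and some nice name $\dot x\in W$. Let
\[\cF=\{Z\subseteq\delta\mid x\in W[t\res Z]\}.\]
By (F1), applied over $W[t\res(Z\cap Z')]$, if $Z,Z'\in\cF$ then $Z\cap Z'\in\cF$. So $\cF$ is a filter, and it is in $\fM$. For each $Z\subseteq\delta$ the forcing theorem gives $\xi_Z<\kappa$ such that $t[\xi_Z]$ forces what is required of $Z$ in (4) or (5). As $|\power(\delta)|<\kappa$, there is $\xi<\kappa$ above all the $\xi_Z$ which separates $\rng t$. Then $(\delta,\cF,t[\xi],\dot x)$ is a chart which represents $x$.

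Next we claim that if $(\delta,\cF,u,\dot x)$ is a chart and $t,t'\in A^\delta$ both extend $u$, then
\begin{equation}\label{kernel}
\dot x^t=\dot x^{t'}\iff t/\cF=t'/\cF.\tag{$\ast$}
\end{equation}
Let $Z=\{j<\delta\mid t(j)=t'(j)\}$. If $Z\in\cF$, then $\dot x^t=\dot x^{t'}$ by (4). Suppose that $Z\notin\cF$. By (2), $t(j)=t'(k)$ is possible only if $j=k$. So $t\res(\delta\setminus Z)$ and $t'\res(\delta\setminus Z)$ are mutually generic over $W[t\res Z]$. If $\dot x^t=\dot x^{t'}$, then by (F1) this set is in $W[t\res Z]$, contrary to (5). This proves \eqref{kernel}.

The number of charts in $W$ is at most $(2^\kappa)^W\leq(2^{\mu_\alpha})^\fM=\mu_{\alpha+1}$. So there is an enumeration of the charts of length $\kappa$ in $W_{\alpha+1,\varnothing}$. Given $x\in R_\alpha$, let $\eta$ be least such that the $\eta$th chart $(\delta,\cF,u,\dot x)$ represents $x$, and send $x$ to $(t/\cF,\eta)$, where $t$ is any tuple extending $u$ with $\dot x^t=x$. By \eqref{kernel} this map is well-defined and injective. It is definable from $A$ and the enumeration, so it is in $\fN$.
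\end{proof}

For the second case we need a family of generic filters indexed by all of $2^\kappa$, including the members of $2^\kappa$ which are added later. For $\kappa=\omega$ this is the idea of Solovay's proof in \cite{Solovay}. For uncountable $\kappa$ one must also control the quotient forcings, and the idea of adding a tree whose branches have well-behaved quotients is due to Schlicht \cite{Schlicht}. We prove the version that we need.

\begin{lemma}\label{tree}
Let $U$ be a transitive model of $\ZFC$. In $U$, let $\kappa<\mu$ be regular, let $\QQ=\Col(\kappa,\mu)$, let $\TT$ be the partial functions from $2^{<\kappa}$ to $\QQ$ of size $<\kappa$, ordered by reverse inclusion, and let $\bS$ be $\kappa$-closed. Let $h\times K$ be $\TT\times\bS$-generic over $U$, where $h\colon 2^{<\kappa}\to\QQ$. For $y\in 2^\kappa\cap U[h\times K]$ let $g_y$ be the concatenation of $\langle h(y\res\xi)\mid\xi<\kappa\rangle$. Then:
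\begin{enumerate}
\item every $g_y$ is $\QQ$-generic over $U$, and if $y\neq y'$ then $g_y$ and $g_{y'}$ are mutually generic;
\item $U[h\times K]$ is a generic extension of $U[g_y]$ by a forcing which is $\kappa$-closed in $U[g_y]$ and has size at most $(2^{|\TT\times\bS|})^U$ there.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) it is enough to show that for $y\neq y'$ and a dense open $O\subseteq\QQ\times\QQ$ in $U$, some pair of initial segments of $g_y$ and $g_{y'}$ is in $O$. If $p\in\TT$ is defined on all the proper initial segments of $u\in 2^{<\kappa}$, we write $p^\ast(u)\in\QQ$ for the concatenation of its values on them.

Suppose first that $\kappa=\omega$. Any condition in $\TT$ extends to some $p$ with domain $2^{<n}$, where $n$ is as large as we like. By treating the finitely many pairs one after another, we find sequences $q_u$ for $u\in 2^n$ such that $(p^\ast(u)\cat q_u,\,p^\ast(u')\cat q_{u'})\in O$ whenever $u\neq u'$. Extend $p$ by giving each $u\in 2^n$ the value $q_u$. By genericity $h$ has this property at infinitely many levels $n$, and a level where $y\res n\neq y'\res n$ gives (1). Clause (2) follows from (F2).

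Suppose now that $\kappa>\omega$. Let $\dot y$ be a name for $y$ which is forced to be in $2^\kappa$. We say that $u\in 2^{<\kappa}$ is a \textbf{stem} of $(p,r)\in\TT\times\bS$ if $(p,r)\forces\check u\subseteq\dot y$, every proper initial segment of $u$ is in $\dom p$, and no $v\supseteq u$ is in $\dom p$. A condition has at most one stem, since the stem is forced to be the first initial segment of $\dot y$ outside $\dom p$. Let $\DD_{\dot y}$ be the set of conditions which have a stem, and let $\pi(p,r)=p^\ast(u)$, where $u$ is the stem of $(p,r)$. Strengthening a condition within $\DD_{\dot y}$ can only extend its stem, so $\pi$ preserves the order. The maximal condition has the empty stem, and each $(p,r)\in\DD_{\dot y}$ forces that $\pi(p,r)$ is an initial segment of $g_{\dot y}$.

We make two observations about $\DD_{\dot y}$.

(a) Let $\langle(p_i,r_i)\mid i<\gamma\rangle$ be a descending sequence in $\DD_{\dot y}$ with stems $u_i$, where $\gamma<\kappa$, and let $r$ be any lower bound of the $r_i$. Then $u=\bigcup_i u_i$ is a stem of $(\bigcup_i p_i,r)$. Indeed, a proper initial segment of $u$ is a proper initial segment of some $u_i$, and an extension of $u$ extends every $u_i$, so it is in no $\dom p_i$. It follows that $\pi(\bigcup_i p_i,r)=\bigcup_i\pi(p_i,r_i)$.

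(b) $\DD_{\dot y}$ is dense. Starting from any $(p_0,r_0)$, choose $(p_{n+1},r_{n+1})\leq(p_n,r_n)$ and $u_n$ such that $u_n$ is longer than every member of $\dom p_n$, $(p_{n+1},r_{n+1})\forces\check u_n\subseteq\dot y$, and $\dom p_{n+1}$ contains $u_n$ and all its initial segments. If $r$ is a lower bound of the $r_n$, then $\bigcup_n u_n$ is a stem of $(\bigcup_n p_n,r)$.

To prove (1), let $\dot y'$ be a similar name for $y'$, and take any condition which forces $\dot y\neq\dot y'$. Extend it to decide incompatible initial segments of $\dot y$ and $\dot y'$, and to have these sequences and all their initial segments in the domain of its first coordinate. Alternating $\omega$ times between $\DD_{\dot y}$ and $\DD_{\dot y'}$ and using (a), we get a further extension $(p,r)$ which is in both sets. Its two stems $u$ and $u'$ are distinct, and neither is in $\dom p$. Choose $q,q'$ with $(p^\ast(u)\cat q,\,p^\ast(u')\cat q')\in O$. Then $(p\cup\{(u,q),(u',q')\},r)$ forces what we need, and (1) follows by density.

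To prove (2), we check that $\pi\colon\DD_{\dot y}\to\QQ$ is a projection. If $(p,r)$ has stem $u$ and $q\in\QQ$, then every extension of $(p\cup\{(u,q)\},r)$ in $\DD_{\dot y}$ is mapped to an extension of $\pi(p,r)\cat q$, and by (b) there is such an extension. By (b) and (F3), $U[h\times K]$ is a generic extension of $U[g_y]$ by
\[\{d\in\DD_{\dot y}\mid\pi(d)\subseteq g_y\}.\]
A descending sequence of length $<\kappa$ in this order which lies in $U[g_y]$ lies in $U$, as $\QQ$ is $\kappa$-closed. By (a) it has a lower bound whose image is still an initial segment of $g_y$. So the order is $\kappa$-closed in $U[g_y]$.
\end{proof}

\begin{prop}\label{large}
If $Y\subseteq R$ has support $(\alpha,E)$ and $Y\nsubseteq R_\alpha$, then there is an injection from $R$ into $Y$ in $\fN$.
\end{prop}
\begin{proof}
Let $x\in Y\setminus R_\alpha$. By enlarging $E$ we may assume that $x\in W_{\beta,E}$ for some $\beta>\alpha$. Let $W=W_{\alpha,E}$, so $x\notin W$, and write $Y=\{z\mid\varphi(z,w,A,R)\}$ with $w\in W$. We regard $\fM[G\times H]$ as an extension of $W$ by $\CC_{(\alpha,\kappa)}\times\Add(\kappa,\kappa\setminus E)$, and keep the notation $\dot A$ and $\dot R$ for the induced names.

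Let $\dot x\in W$ be a $\CC_{(\alpha,\beta]}$-name for $x$. There is $(q,p)\in G_{(\alpha,\kappa)}\times H_{\kappa\setminus E}$ such that over $W$,
\begin{equation}\label{forced}
(q,p)\forces\varphi(\dot x,\check w,\dot A,\dot R).\tag{$\ast\ast$}
\end{equation}
The support of $q$ is bounded in $\kappa$, so by increasing $\beta$ we may assume that $q\in\CC_{(\alpha,\beta]}$. By strengthening $q$ we may also assume that it forces $\dot x$ to be a member of $2^\kappa$ which is not in $W$.

Let $\QQ$ and $\TT$ be as in Lemma~\ref{tree} for $\mu=\mu_\beta$. In $\fM$, the forcing $\TT$ is $\kappa$-closed, has size $\mu_\beta$, and collapses $\mu_\beta$ to $|2^{<\kappa}|=\kappa$. Using Lemma~\ref{absorb} we fix two equivalences in $\fM$. The first is between $\CC_{(\alpha,\beta]}$ and $\TT$, and we let $h$ be the $\TT$-generic which corresponds to $G_{(\alpha,\beta]}$. The second is between $\QQ$ and the restriction of $\CC_{(\alpha,\beta]}$ below $q$. For $y\in R$ define $g_y$ from $h$ as in Lemma~\ref{tree}. Let $K_y$ be the filter on $\CC_{(\alpha,\beta]}$ which corresponds to $g_y$ under the second equivalence, so $q\in K_y$, and let
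\[x_y=\dot x^{K_y}.\]

We first check that this defines an injective map. Given $y,y'\in R$, choose $\gamma>\beta$ and a small $F\supseteq E$ such that $y,y'\in W_{\gamma,F}$, and let $U=W_{\alpha,F}$. Then $W_{\gamma,F}=U[h\times G_{(\beta,\gamma]}]$, and Lemma~\ref{tree} applies over $U$ with $\bS=\CC_{(\beta,\gamma]}$. So $g_y$ and $K_y$ are generic over $U$, hence over $W$, and $x_y\in R\setminus W$. If $y\neq y'$, then $K_y$ and $K_{y'}$ are mutually generic over $W$, and $x_y\neq x_{y'}$ by (F1). The map $y\mapsto x_y$ is definable from $R$ and parameters in $W_{\beta,E}$, so it is in $\fN$.

It remains to show that $x_y\in Y$, which we do by completing $K_y$ to a rearrangement. Keep $\gamma$, $F$ and $U$ as above. The models $U$ and $U[K_y]=U[g_y]$ are extensions of $\fM$ by forcings of size at most $\mu_\beta$. So $(2^{\mu_\gamma})^U=\mu_{\gamma+1}$, and this cardinal is regular in $U[K_y]$. By Lemma~\ref{tree}(2), $W_{\gamma,F}$ is an extension of $U[K_y]$ by a $\kappa$-closed forcing $\DD$ of size at most $\mu_{\gamma+1}$. Therefore $W_{\gamma+1,F}$ is an extension of $U[K_y]$ by $\DD\times\Col(\kappa,\mu_{\gamma+1})$. By Lemma~\ref{absorb} in $U[K_y]$, this product is equivalent to $\CC_{(\beta,\gamma+1]}$. So there is a filter $K'$, $\CC_{(\beta,\gamma+1]}$-generic over $U[K_y]$, with
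\[U[K_y][K']=W_{\gamma+1,F}.\]

Let $G'=G_{[0,\alpha]}\times K_y\times K'\times G_{(\gamma+1,\kappa)}$. The filter $G_{(\gamma+1,\kappa)}\times H_{\kappa\setminus F}$ is generic over $W_{\gamma+1,F}$. So by the product lemma $G'\times H$ is $\PP$-generic over $\fM$, and it generates $\fM[G\times H]$. It interprets $\dot A$ as $A$, because $H$ was not changed. Whenever $\gamma+1\leq\varepsilon<\kappa$ and $F'\supseteq F$ is small we have
\[\fM[G'_{[0,\varepsilon]}\times H_{F'}]=W_{\varepsilon,F'},\]
and these pairs $(\varepsilon,F')$ are cofinal, so it interprets $\dot R$ as $R$. Thus $G'\times H$ is a rearrangement. It agrees with $G\times H$ on the factor which generates $W$, it contains $(q,p)$, and it interprets $\dot x$ as $x_y$. By \eqref{forced} we have $\varphi(x_y,w,A,R)$, that is, $x_y\in Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{dc}, $\fN\models\ZF+\DC_{<\lambda}$. Clause (1) follows from Proposition~\ref{order}, and clause (2) is Proposition~\ref{power}. By Lemma~\ref{cont}(1), $R$ is the set $2^\kappa$ of $\fN$. Let $Y\subseteq R$ be in $\fN$, with support $(\alpha,E)$. If $Y\subseteq R_\alpha$, then $|Y|\leq|X|$ by Proposition~\ref{small}. Otherwise $|Y|=|R|$ by Proposition~\ref{large} and the Cantor--Bernstein theorem. This is clause (3).

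Finally, suppose that $|X|\leq|Y|\leq|\power(X)|$ in $\fN$. By (2) we may assume that $Y\subseteq 2^\kappa$. By (3) and the Cantor--Bernstein theorem, $|Y|=|X|$ or $|Y|=|\power(X)|$.
\end{proof}

\section{Consequences of the Theorem}

We now make two choices of $\lambda$ and $\kappa$. The construction used no large cardinals, so in the usual way it gives consistency results relative to $\ZF$.

\begin{theorem}
If $\ZF$ is consistent, then it is consistent with $\ZF$ that there is a set of real numbers $X$ such that $\CH(X)$ holds and $X$ has an infinite Dedekind-finite subset. In particular, $\ZF$ does not prove that $\CH(X)$ implies that $X$ can be well-ordered.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{main} with $\lambda=\kappa=\omega$. Since $|X|\leq|\power(X)|=|2^\omega|$, we may replace $X$ by a set of reals of the same cardinality. It contains a copy of $A$, which is infinite, and is Dedekind-finite by Proposition~\ref{order}.
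\end{proof}

\begin{theorem}\label{withdc}
Let $\theta$ be an infinite cardinal and let $(P,\preceq)$ be a partial order, both in $\fM$. There is an extension of $\fM$, with the same cardinals up to $\theta^+$, which satisfies $\ZF+\DC_\theta$ and contains a set $X$ such that $\CH(X)$ holds, $X$ cannot be well-ordered, and $(P,\preceq)$ embeds into the cardinals below $|X|$, with respect to both $\leq$ and $\leq^\ast$.
\end{theorem}
\begin{proof}
In $\fM$ take a regular $\lambda$ above $\theta$ and $|P|$, and let $\kappa=\lambda^+$. We may assume that $P\subseteq\kappa$. Let $\fN$ and $X$ be given by Theorem~\ref{main}. By Proposition~\ref{order}, the map $z\mapsto|D_{\{z'\in P\mid z'\preceq z\}}|$ is an embedding for both orders.
\end{proof}

The set $X$ in Theorem~\ref{withdc} has to depend on $\theta$. The following observation is the classical argument of \cite{LT,Specker}, with a choice function in place of the second instance of the continuum hypothesis.

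\begin{prop}[$\ZF$]
Suppose that $X$ is infinite, $\CH(X)$ holds, and every family of non-empty sets indexed by $\aleph(X)$ has a choice function. Then $\power(X)$ can be well-ordered.
\end{prop}
\begin{proof}
Specker proved that $\CH(X)$ implies $|X|+|X|=|X\times X|=|X|$ (see \cite{Specker,KP}). Hence $|\power(X)\times\power(X)|=|\power(X)|$. For each $\eta<\aleph(X)$ choose a reflexive well-ordering of type $\eta$ of a subset of $X$. This shows that $\aleph(X)\leq|\power(X\times X)|=|\power(X)|$, and so
\[|X|<|X|+\aleph(X)\leq|\power(X)|.\]
By $\CH(X)$ there is a bijection from the disjoint union of $X$ and $\aleph(X)$ onto $\power(X)\times\power(X)$. By Cantor's theorem the image of $X$ is disjoint from $\{Z\}\times\power(X)$ for some $Z\subseteq X$. This copy of $\power(X)$ lies in the image of $\aleph(X)$, so it can be well-ordered.
\end{proof}

So the answer to Specker's question is positive under choice for all well-ordered families, and negative under any single $\DC_\theta$. We do not know whether the set of all real numbers, or any other power set, can be a counterexample. Nor do we know whether one model can contain counterexamples of a proper class of different cardinalities.

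\end{document}
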